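\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\IR}{{\mathbb R}}
\newcommand{\IN}{{\mathbb N}}
\newcommand{\IQ}{{\mathbb Q}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fJ}{{\mathfrak J}}
\newcommand{\bY}{{\mathbf Y}}
\newcommand{\ol}{\overline}
\newcommand{\sm}{\setminus}
\newcommand{\ev}{\mathrm{ev}}

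\begin{document}
\title[Equivariant desingularization of a subanalytic set]
{Equivariant desingularization of a subanalytic set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact subanalytic set can be desingularized by a finite sequence of global oriented blowings-up, in such a way that every local analytic isomorphism of the set lifts. In particular, actions of non-compact groups and tangent vector fields lift. We also obtain equivariant forms of Hironaka's rectilinearization theorem and of the global smoothing theorem of Bierstone and Parusi\'nski.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

The singularities of an analytic space can be resolved in a way that respects all local isomorphisms of the space \cite{BMinv}. This property allows one to glue resolutions, and to lift group actions and vector fields. Its analogue for subanalytic sets has been missing. Hironaka's uniformization and rectilinearization theorems \cite{Hiro,BMihes} are built from local blowings-up and depend on many choices. Bierstone and Parusi\'nski \cite{BP} obtained a global smoothing by cutting the ambient manifold into small cells, which destroys its symmetries. They also showed that the natural alternative, flattening by global blowings-up, is not available over the reals.

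In this article we prove that a compact subanalytic set has a desingularization to which \emph{all} local isomorphisms lift. It is obtained by global blowings-up, provided that these are taken in the oriented sense, so that they create corners.

\subsection{Equivariant desingularization}\label{subsec:results}
``Analytic'' always means real-analytic. Let $X$ be a compact subanalytic subset of dimension $k$ of an analytic manifold $V$. Let $U$ be the set of points near which $X$ is a $k$-dimensional analytic submanifold. A \emph{local isomorphism} of $X$ is a homeomorphism between open subsets of $X$ which, like its inverse, is locally the restriction of an analytic mapping of $V$.

\begin{theorem}[Non-embedded desingularization]\label{thm:nonemb}
There are a compact analytic manifold with corners $X'$ and an analytic mapping $\varphi:X'\to V$, with image $\ol U$, such that:
\begin{enumerate}
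\item $\varphi^{-1}(U)$ is the interior of $X'$, and $\varphi$ maps it isomorphically onto $U$;
\item every local isomorphism $X_1\to X_2$ of $X$ lifts to a unique analytic isomorphism $\varphi^{-1}(X_1)\to\varphi^{-1}(X_2)$.
\end{enumerate}
\end{theorem}

A \emph{tower} will mean a finite sequence of oriented blowings-up with closed smooth centres, in which the boundary coordinates may carry weights; see \S\ref{subsec:towers}.

\begin{theorem}[Embedded desingularization]\label{thm:emb}
There is a tower $\sigma:V'\to V$, with centres over $\ol U\sm U$, such that:
\begin{enumerate}
\item $\sigma^{-1}(\ol U\sm U)$ is the boundary of $V'$;
\item the closure of $\sigma^{-1}(U)$ is a submanifold transverse to the boundary;
\item every analytic isomorphism between open subsets of $V$ that preserves $X$ lifts to each stage of the tower.
\end{enumerate}
\end{theorem}

\begin{theorem}[Rectilinearization]\label{thm:rect}
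Let $X_1,\dots,X_r$ be compact subanalytic subsets of $V$. There is a tower $\sigma:V'\to V$ such that each $\sigma^{-1}(X_i)$ is a union of strata of the manifold with corners $V'$, and every analytic isomorphism between open subsets of $V$ that preserves each $X_i$ lifts.
\end{theorem}

No finiteness, properness or tameness is assumed of the symmetries.

\begin{corollary}\label{cor:main}
\begin{enumerate}
\item An analytic action of a Lie group on $V$ that preserves $X$ lifts to analytic actions on $V'$ and $X'$. An analytic vector field on an open subset of $V$, whose flow preserves $X$, lifts to analytic vector fields tangent to the boundary.
\item There are a compact analytic manifold $X''$ without boundary and an analytic mapping $\psi:X''\to V$ onto $\ol U$, such that $\psi$ is a trivial finite covering over $U$, the set $\psi^{-1}(\ol U\sm U)$ is a simple normal crossings hypersurface, and every local isomorphism of $X$ lifts to $X''$.
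\end{enumerate}
\end{corollary}

Part (2) is an equivariant form of \cite[Thm.\,1.1]{BP}. There, $U$ is only an open subset of the smooth part, and the authors expected that it could not always be the whole. Equivariance leaves no such freedom, since local isomorphisms act transitively on the smooth part.

\begin{example}\label{ex:osgood}
The closure of $\{z=xe^{y/x},\ 0<y<x<1\}$ in $\IR^3$ is Osgood's example of a subanalytic set that is not semianalytic. Homotheties are local isomorphisms at the origin. They preserve no Riemannian metric and no partition into cubes, so neither averaging nor the construction of \cite{BP} is compatible with them.

The obstruction to flattening in \cite[\S3]{BP} is a compact analytic arc that lies in no closed analytic curve, and so in no global centre of dimension one. After oriented blowing-up of its endpoints, such an arc is a closed submanifold. This is why corners appear.
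\end{example}

\begin{remark}\label{rem:scope}
For a closed set $X$ that is not compact, our proof gives the same results over any relatively compact open subset of $V$. By taking a disjoint union, finitely many sets can be desingularized compatibly with all local isomorphisms between them. The construction involves choices, however. We do not obtain a universal algorithm, as in \cite{BMinv}, that treats all sets at once.
\end{remark}

\subsection{Earlier work and method}\label{subsec:method}
Besides \cite{BP}, the closest results are the uniformization of semialgebraic sets by Nash manifolds with corners of Carbone and Fernando \cite{CF}, and the strict triangulations of Paw{\l}ucki \cite{Paw} and of Fernando, Ghiloni and Paw{\l}ucki \cite{FGP}. These constructions do not address symmetries. Canonical desingularization does not apply directly, even to a semianalytic set, because the sheaf of functions vanishing on such a set is in general not coherent.

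Our starting point is that, at each point of the blowing-up of a sum of ideals, one of the summands is principal. So an ideal can be replaced by the sum of its translates, which is invariant. This idea goes back to Sumihiro's equivariant Chow lemma \cite{Sum}. The related use of ideals of coefficients comes from Hironaka's flatteners and from Parusi\'nski \cite{Psub}.

There are two difficulties. First, after one blowing-up, the translates of the next centre are defined only on open subsets, and their sum is not coherent. We replace this sum by finitely many coherent ideals at each point (Lemma \ref{lem:system}). Second, the symmetries form a wild set. Along a stratum, we replace them by a finite-dimensional subanalytic family of jets (Proposition \ref{prop:stratum}). We then pass to smaller strata by a compactness argument in the style of Zariski, and of Hironaka's \emph{vo\^ute \'etoil\'ee}. The proof is by induction on the ambient dimension.

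\section{Blowings-up and tame ideals}\label{sec:prelim}

\subsection{Towers}\label{subsec:towers}
A \emph{manifold with corners} $W$ is locally modelled on $Q=[0,\infty)^p\times\IR^q$, with coordinates $(x,y)$. A function is analytic if it extends analytically across the boundary. The boundary $\partial W$ is always given as the union of a finite ordered list of closed \emph{faces}, not necessarily connected. Near any point, the hyperplanes $\{x_i=0\}$ are the germs of distinct faces. A \emph{boundary divisor} is a union of faces. A \emph{stratum} is a component of the set of points that lie on exactly some given faces. A \emph{monomial} means a monomial in the $x_i$, and an ideal is \emph{monomial} if one monomial generates it.

A \emph{submanifold} is a locally closed set given, in suitable local coordinates, by
\[
x_i=0\quad(i\in I),\qquad y_j=0\quad(j\in J)
\]
(a p-submanifold, in the language of \cite{Mel}). It is \emph{pure} if its dimension and the faces indexed by $I$ are the same at all points. It is \emph{transverse} if $I=\emptyset$.

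Let $C$ be a closed pure submanifold of positive codimension. Attach positive integers $a_i$ to the faces $i\in I$. The \emph{blowing-up} of $C$ with these weights is given by
\[
x_i=r^{a_i}\xi_i,\qquad y_j=r\eta_j,\qquad r\ge0,\quad \xi_i\ge0,\quad |\xi|^2+|\eta|^2=1.
\]
It does not depend on the coordinates. Its faces are the strict transforms of the old faces, followed by $\{r=0\}$. If $C$ is a face, the blowing-up extracts a root of its equation.

Fix a common multiple $a$ of the weights, and let $\fa_C$ be the ideal of functions whose pull-back is divisible by $r^a$. Suppose that an analytic mapping to $W$ pulls $\fa_C$ back to $(m^a)$, where $m$ is a monomial. Then the quotients $x_i/m^{a_i}$ and $y_j/m$ are analytic, with no common zero. Hence:
\begin{equation}\label{eq:lift}
\text{\emph{if $\fa_C$ pulls back to $(m^a)$, then the mapping lifts to the blowing-up.}}
\end{equation}

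A \emph{tower over} $F\subset W$ is a finite sequence of blowings-up whose centres map into $F$. If $F$ is closed, we identify $W\sm F$ with its inverse image. For $Z\subset W\sm F$, we write $\ol Z$ for the closure of $Z$ in whichever manifold is being considered.

Let $\cG$ be any set of face-preserving analytic isomorphisms between open subsets of $W$, closed under inverses and restrictions. \emph{Invariant} means invariant under $\cG$. The elements of $\cG$ lift to the blowing-up of an invariant centre. A tower is \emph{invariant} if all its centres are. We write $\cG|\Omega$ for the set of elements with domain and range in an open set $\Omega$.

The theorems of \S\ref{subsec:results} will follow from the next statement.

\begin{theorem}\label{thm:main}
Let $W$ be a compact manifold with corners, and let $Z\subset W$ be an invariant subanalytic pure submanifold. There is an invariant tower over $\ol Z\sm Z$ after which $\ol Z$ is a submanifold.
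\end{theorem}

\subsection{Definable sets}\label{subsec:definable}
\emph{Definable} means globally subanalytic. Non-compact manifolds will have finite definable atlases. We use freely analytic cell decomposition, definable choice, Sard's theorem and the {\L}ojasiewicz inequality \cite{DMgeom}. \emph{Generic} means outside a nowhere dense definable set. We also use the following results.

\begin{itemize}
\item \emph{Tamm's theorem with parameters} \cite{DMtamm}. For a definable family of functions $f_t$, the set of $(t,v)$ such that $f_t$ is analytic near $v$ is definable. Boundary points are included by substituting $x_i=\xi_i^2$. The same then holds for the property of being a submanifold.
\item \emph{Description by terms} \cite[Cor.\,2.15]{DMM}. Call a \emph{term} an expression built from constants and coordinates by field operations, roots and restricted analytic functions. Definable functions are piecewise given by terms, and definable sets by sign conditions on terms.
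\item \emph{Preparation} \cite{Plip,LR}. Piecewise in $u$, and for $y>0$ small depending on $u$, a definable function $f(u,y)$ is zero or of the form
\[
a(u)\,y^\alpha\,\Phi\bigl(b(u),(y/d(u))^{1/\kappa}\bigr).
\]
Here $\alpha\in\IQ$, $\kappa\in\IN$, the functions $a,b,d$ are definable, and $\Phi$ is an analytic unit near the compact closure of the range of its arguments.
\end{itemize}

Let $F\subset W$ be closed and definable, of dimension $k$. Its \emph{regular part} $S$ is the set of points near which $F$ is a $k$-dimensional submanifold of a single stratum of $W$. It is definable and open in $F$, and $\dim F\sm S<k$. It is invariant if $F$ is.

A \emph{type} $c$ is an ultrafilter of definable subsets of $W$. Its dimension is the least dimension of a member. A property holds \emph{along} $c$ if it holds on some member. If every type contains a member of a given family of definable sets, then finitely many members of that family cover $W$. We call this \emph{compactness}.

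A type $c'$ is a \emph{specialization} of $c$ if it contains all closed members of $c$. In that case $c'=c$ or $\dim c'<\dim c$. If $W$ is compact, then $c$ converges to a point $\lim c$, which is also the limit of its specializations.

\begin{lemma}\label{lem:expand}
Let $f(u,y)$ be definable, where $u\in\IR^m$ and $y\in Q$. Let $c$ be an $m$-dimensional type on $\IR^m$, along which $f(u,\cdot)$ is analytic near $0$. Then there are a convergent power series $G$, and definable functions $a$, $b=(b_i)$, $\delta=(\delta_j)$ of $u$, with $\delta_j>0$ and $b\to0$ along $c$, such that, along $c$,
\[
f(u,y)=a(u)\,G\bigl(b(u),y/\delta(u)\bigr)\qquad\text{for small }y/\delta(u).
\]
The functions $\delta_j$ may be decreased. In particular, $f$ is analytic in $(u,y)$ near $(u,0)$, for generic $u$.
\end{lemma}

\begin{proof}
Let $r=p+q$, and number the coordinates of $Q$ as $y_1,\dots,y_r$. Apply preparation to $y_r,\dots,y_1$ in turn, in the region $0<y_r\ll\dots\ll y_1$. At each stage, subtract their limits from the bounded functions that occur in the unit, and prepare them in the next variable. Unless $f$ vanishes in this region, we get
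\begin{equation}\label{eq:prep}
f=a(u)\,y^\alpha\,\Phi\bigl(b(u),d_1(u)y^{\gamma_1},\dots,d_l(u)y^{\gamma_l}\bigr)
\end{equation}
on a set $\{0<y_1<\epsilon(u),\ 0<y_{j+1}<\epsilon(u)y_j^\kappa\}$. Here $\Phi$ is a convergent series, $b\to0$, and $\alpha,\gamma_i\in\IQ^r$. The last nonzero entry of each $\gamma_i$ is positive.

Choose $\lambda\in\IN^r$ increasing so fast that all $\lambda\cdot\gamma_i>0$, and that the curves $y_j=z_j\tau^{\lambda_j}$, with $z_j>0$, enter this set as $\tau\to0$. Expanding in $\tau$ shows that the Taylor series of $f(u,\cdot)$ is the sum of those terms of \eqref{eq:prep} whose exponent in $y$ belongs to $\IN^r$.

Take $\delta_j=\delta_0^{\lambda_j}$, where $\delta_0(u)$ is so small that $d_i'=d_i\delta_0^{\lambda\cdot\gamma_i}\to0$. Up to a factor depending only on $u$, these terms form a convergent series in $b$, $d'$ and $y/\delta$. We can decrease $\delta$ by adding the ratios of new to old values to the list $b$. So we can assume that $f(u,\cdot)$ is analytic on the box $|y_j|<\delta_j(u)$, and the identity follows by analytic continuation.
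\end{proof}

From now on a codimension $m\ge1$ is fixed. We call a closed set \emph{good} at a point if, near that point, it is empty or a transverse submanifold of codimension $m$. The good locus of a definable set is open and definable.

\begin{lemma}\label{lem:fibres}
Let $W\to T$ be a definable analytic mapping to a manifold without boundary, submersive on every stratum. Let $Z\subset W$ be definable, and let $h$ be a definable function on $Z$. For generic $t\in T$, the following hold at every point $w$ of the fibre $W_t$.
\begin{enumerate}
\item $w\in\ol Z$ if and only if $w\in\ol{Z_t}$.
\item $w$ is a limit of points of $Z$ along which $h$ is bounded, if and only if it is such a limit of points of $Z_t$.
\item $\ol Z$ is good at $w$ if and only if $\ol{Z_t}$ is good at $w$. In that case $\ol Z\to T$ is submersive on strata near $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (1) is standard. Suppose that (2) fails on an open set of parameters. Choose a point and a bound for $h$ definably in $t$. A single bound $C$ then serves on a smaller open set, contrary to (1) for $Z\cap\{|h|\le C\}$.

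In (3), Sard's theorem gives submersivity and the direct implication. Suppose that the converse fails on an open set. Choose an analytic section $w(t)$ of points where it fails, lying in one stratum, and take coordinates centred along this section. After shrinking, each $\ol{Z_t}$ is the graph of an analytic function of the same coordinates, in a box independent of $t$. By Lemma \ref{lem:expand}, this function is jointly analytic at generic $t$. This is a contradiction.
\end{proof}

\subsection{Tame ideals}\label{subsec:tame}
An ideal sheaf on a definable open set $\Omega$ is \emph{tame} if $\Omega$ has a finite covering by definable open sets, on each of which the ideal is generated by finitely many definable analytic functions. The ideal of a closed definable submanifold is tame.

A type $c$ contains a cell of dimension $\dim c$, lying in one stratum, that is an analytic graph $v=h(u)$ in some chart. Put $y=v-h(u)$. We call $(u,y)$ \emph{coordinates along} $c$. The boundary coordinates that vanish along $c$ are among the $y_j$.

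\begin{lemma}\label{lem:chart}
Given finitely many definable analytic functions on an open member of $c$, there is a definable analytic chart $(\chi(u),y/\delta(u))$ on a smaller open member, with values in a ball, with the following property. Each of the functions is a nowhere vanishing function times the restriction of a function analytic on a larger ball.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:expand} in coordinates along $c$, with $u$ bounded. Then apply \cite[Thm.\,1.1]{BP} to the closure of the graph of $b$. The type lifts to the resulting compact manifold. Let $\chi$ be given by local coordinates at the limit of the lifted type.
\end{proof}

By this lemma and compactness, local operations on coherent ideals preserve tameness. This applies to sums, products, quotients $(\cI:\cI')$, saturation by a boundary divisor, and division by the largest monomial factor.

We need one more such operation. Let $\cW\to W$ be a definable mapping that is locally a projection $W\times\IR^l\to W$, and let $\cI$ be a tame ideal on $\cW$. The \emph{coefficient ideal} of $\cI$ at a point $v$ over $w$ is the smallest ideal $\cJ\subset\cO_{W,w}$ such that $\cI_v\subset\cJ\cO_{\cW,v}$. It is generated by the Taylor coefficients, in the fibre variables, of generators of $\cI$. It is also generated by the restrictions of $\cI$ to the constant sections near $v$.

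By Krull's theorem and analytic continuation, the coefficient ideal is constant on each component of a fibre. The coefficient ideals along a definable analytic section form a tame ideal. Indeed, Lemma \ref{lem:chart} along the section only rescales the fibre variables. It reduces us to an analytic function on a ball, where finitely many coefficients suffice by \cite{Frisch}.

We use canonical resolution of singularities in the following form.

\begin{theorem}[Principalization]\label{thm:princ}
Let $\cI$ be a tame ideal on $\Omega$, with nowhere dense zero set. There is a definable tower on $\Omega$ over this zero set, with all weights $1$, after which $\cI$ is monomial. It is invariant under all face-preserving local isomorphisms that preserve $\cI$. Up to empty blowings-up, it commutes with restriction to open subsets.
\end{theorem}

For a coherent ideal near a compact subset of a manifold with an ordered normal crossings divisor, and for ordinary blowings-up, this is due to Bierstone and Milman \cite[Thms.\,1.10, 13.2]{BMinv}, \cite{BMfunct}; see also \cite{Wlo}. An oriented blowing-up with weights $1$ is locally a quadrant in the ordinary one, so the statement carries over to corners. For a tame ideal, apply it to a finite union of charts from Lemma \ref{lem:chart}, and glue by functoriality. At the end, split each centre into pure pieces.

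\begin{lemma}\label{lem:coherent}
Let $E$ be a boundary divisor, and let $X$ be a closed transverse submanifold of $\Omega\sm E$ of codimension $m$. Let $\cI$ be a tame ideal on $\Omega$ that coincides outside $E$ with the ideal of $X$. Then there is a definable tower on $\Omega$ over $E$, after which $\ol X$ is good everywhere. It is invariant if $\cI$ is.
\end{lemma}

\begin{proof}
Suppose first that $E$ is the whole boundary. Principalize $\cI$. Over the interior, the first non-empty centre lies in $X$ and is invariant under all local isomorphisms preserving $X$. So it equals $X$. Stop just before this step. The earlier centres lie over $E$, and $\ol X$ is a union of components of the next centre.

In general, double $\Omega$ across each face not in $E$, by putting $x_i=t_i^2$, as in \cite[\S2.2]{BP}. Apply the first case to the double. The centres are invariant under the reflections $t_i\mapsto-t_i$.

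Write such a centre locally as a graph over some of the coordinates. Each remaining $t_i$ vanishes on it, by symmetry, and each remaining $y_j$ is an even function of the $t_i$. So the centre is the double of a submanifold $C$. Its blowing-up is the double of the blowing-up of $C$ with weight $2$ on the doubled faces containing $C$. Thus the tower descends to $\Omega$. The same argument shows that $\ol X$ descends to a transverse submanifold.
\end{proof}

\section{Systems of ideals}\label{sec:systems}

In this section and the next, $W$ is compact of dimension $n$, and we assume Theorem \ref{thm:main} in dimension less than $n$, for every $\cG$. The case $n=0$ is trivial.

\subsection{Extension of towers}\label{subsec:extension}
A blowing-up of a face is induced by the blowing-up of $W$ with the same centre, where the face itself is given weight $1$. Therefore:
\begin{equation}\label{eq:face}
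\text{\emph{Theorem \ref{thm:main} holds for $W$ if $Z$ lies in a face.}}
\end{equation}

\begin{lemma}\label{lem:extend}
Let $\Omega$ be an invariant definable open set, and let $F\subset\partial W$ be closed. Every invariant definable tower on $\Omega$ over $F$ is the restriction of an invariant tower on $W$ over $F$.
\end{lemma}

\begin{proof}
The first centre $C$ lies in a face, and $\ol C\sm C\subset F\sm\Omega$. Use \eqref{eq:face} to make $\ol C$ a submanifold. Blow it up with the given weights, and continue with the next centre.
\end{proof}

\begin{lemma}\label{lem:boundary}
Let $F\subset\partial W$ be invariant, closed and definable. There is an invariant tower over $F$ after which the inverse image of $F$ is a boundary divisor. Over the regular part $S$ of $F$, it is the blowing-up of $S$ with weights $1$.
\end{lemma}

\begin{proof}
Removing regular parts successively gives a filtration $F=F_k\supset F_{k-1}\supset\cdots$ by invariant closed sets. Suppose that the inverse image of $F_{j-1}$ is already a boundary divisor $D$. Each pure piece of $F_j\sm F_{j-1}$ is closed in the complement of $D$. Taking these pieces one at a time, make the closure of each a submanifold by \eqref{eq:face}, and blow it up.
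\end{proof}

The next lemma allows us to discard nowhere dense subsets of a stratum, even if they are not invariant.

\begin{lemma}\label{lem:generic}
Let $\pi:W_1\to W$ be an invariant tower. Let $F\subset\partial W$ be invariant, closed and definable, with regular part $S$. Let $S_0\subset S$ be dense, open and definable, and put $\Omega_0=W\sm(F\sm S_0)$. Let $\tau$ be a definable tower on $\pi^{-1}(\Omega_0)$ over $S_0$, invariant under $\cG|\Omega_0$. Then there is a $\cG$-invariant tower on $W_1$ over $F$ that coincides with $\tau$ after $S_0$ is replaced by a smaller dense open definable set.
\end{lemma}

\begin{proof}
Suppose that the first $j$ steps of $\tau$ have been extended invariantly over $W\sm(F\sm S')$, where $S'\supset S_0$ is invariant, open in $S$ and definable. For $j=0$, take $S'=S$. Let $C$ be the next centre. By Sard's theorem, we can shrink $S_0$ so that $C\to S_0$ is an open mapping.

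Let $\ol C$ be the closure of $C$ over $S'$, and let $\gamma\in\cG$. Over the domain of $\gamma$, the points of $C$ that lie over $S_0\cap\gamma^{-1}(S_0)$ are dense in $\ol C$. Hence $\ol C$ is invariant. The points at which $\ol C$ is not a submanifold project onto an invariant closed subset of $S'$ that misses $S_0$. Remove this subset from $S'$, and blow up $\ol C$.

When all steps have been treated, apply Lemma \ref{lem:extend}.
\end{proof}

\subsection{Principalization and gluing}\label{subsec:gluing}
A \emph{system} on $W$ is a finite family of tame ideals $\cI_i$ on definable open sets $U_i$. Its \emph{domain} is $\bigcup U_i$. Its \emph{members} at $w$ are the elements of the finite set
\[
\fJ(w)=\{(\cI_i)_w:\ w\in U_i\}.
\]
The system is \emph{invariant} if $\cG$ preserves the assignment $w\mapsto\fJ(w)$. The individual $U_i$ and $\cI_i$ need not be invariant.

\begin{lemma}\label{lem:system}
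Let $\fJ$ be an invariant system whose zero sets lie in a closed set $F\subset\partial W$. There is an invariant tower $\sigma$ over $F$ such that, at every point $w'$, all members of $\fJ(\sigma(w'))$ pull back to monomial ideals.
\end{lemma}

\begin{proof}
Given an invariant tower $\pi:W_1\to W$ over $F$, let $B\subset F$ be the closure of the image of the set of points where the conclusion fails. It is invariant and definable. Monomial ideals remain monomial under blowing-up, so it is enough to lower $\dim B$.

Choose a dense open definable subset $S_0$ of the regular part of $B$ on which the conditions $w\in U_i$ and $(\cI_i)_w=(\cI_j)_w$ are locally constant. For $w\in S_0$, let $\cP_w$ be the product of the distinct members of $\fJ(w)$. These germs form a coherent ideal along $S_0$.

At nearby points outside $B$, the factors of $\cP_w$ are still members of the system, so they are already monomial on $W_1$. Divide $\pi^*\cP$ by its largest monomial factor. The quotient is the unit ideal outside $\pi^{-1}(S_0)$. It therefore extends to a tame ideal over $\Omega_0=W\sm(B\sm S_0)$, invariant under $\cG|\Omega_0$.

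Principalize this ideal by Theorem \ref{thm:princ}. If a product of ideals is monomial, then so is each factor. Lemma \ref{lem:generic} now gives an invariant tower for which $B$ has smaller dimension.
\end{proof}

Let $E$ be a boundary divisor. Any finite number of invariant towers over $E$ are dominated by a single one. To see this, pull back the ideals $\fa_C$ of their centres one at a time. Principalize each, extract $a$-th roots along the faces over $E$, and use \eqref{eq:lift}.

\begin{lemma}\label{lem:glue}
Let $\fJ$ be an invariant system with domain $\Omega$, and let $E$ be a boundary divisor. Let $X$ be a closed transverse submanifold of $\Omega\sm E$ of codimension $m$. Suppose that, outside $E$, every member of $\fJ$ is the ideal of $X$. Then there is an invariant tower over $E$ after which $\ol X$ is good at all points over $\Omega$.
\end{lemma}

\begin{proof}
The quotients $(\cI:\cI')$, for $\cI,\cI'\in\fJ(w)$, form an invariant system with zero sets in $E$. Make them monomial by Lemma \ref{lem:system}. The pull-backs of any two members of $\fJ(w)$ then have the same saturation by the inverse image of $E$. These saturations glue to an invariant tame ideal over $\Omega$. Apply Lemmas \ref{lem:coherent} and \ref{lem:extend}.
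\end{proof}

\subsection{Desingularization without symmetries}\label{subsec:nosym}
For a boundary divisor $E$, let $x_E\ge0$ be a continuous definable function that is locally comparable to the monomial defining $E$.

\begin{lemma}\label{lem:nosym}
Let $D$ be a boundary divisor, and let $X$ be a closed definable transverse submanifold of $W\sm D$ of codimension $m$. Let $F\subset D$ and $L\subset W$ be closed definable sets such that $L\cap D\subset F$. Then there is a tower over $F$, not necessarily invariant, after which $\ol X$ is good at every point of $\ol{L\sm F}$. Over the regular part $S$ of $F$, it begins with the blowing-up of $S$.
\end{lemma}

\begin{proof}
We take $\cG$ trivial. By Lemma \ref{lem:boundary}, we can assume that $F$ is a boundary divisor $E$. Let $c$ be a type containing $L\sm E$ that has no proper specialization outside $E$. We claim:

\smallskip
\noindent$(*)$ \emph{After a tower over $E$, there is a ball centred at $\lim c$ that meets the inverse image of $D$ only over $E$, and a coherent ideal on this ball that is the ideal of $X$ outside $E$.}
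\smallskip

By a \emph{punctured neighbourhood} we mean a small ball at $\lim c$ minus the inverse image of $E$; it is connected. All monomials below involve only faces over $E$. Lemma \ref{lem:system}, applied to a single ideal on a ball, lets us principalize any ideal germ at $\lim c$ whose zero set lies over $E$. This has two consequences.

(i) \emph{If $g$ is analytic at $\lim c$ and nonzero along $c$, it can be made a monomial times a unit.} By the choice of $c$, there is a closed member $L'$ of $c$ such that $g$ is defined and nonzero on $L'\sm E$. So $|g|\ge x_E^\kappa$ along $c$, for some $\kappa$, by the {\L}ojasiewicz inequality. Principalize the ideal generated by $g$ and the $(\kappa+1)$-th power of the equation of $E$. At the new limit point, $g$ generates it.

(ii) \emph{If $g$ is analytic, $g'$ is a monomial, and $g/g'$ is bounded along $c$, then $g/g'$ can be made analytic.} Principalize $(g,g')$.

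Take coordinates $(u,y)$ along $c$, where $y=v-h(u)$ and $(u,v)$ is a chart at $\lim c$. We show by induction that any term in $u$ can be made, on a punctured neighbourhood, either zero or a Laurent monomial times a unit.

Products and inverses are clear. For roots, extract roots along the faces over $E$. A coordinate, or a sum of two terms already treated, is an analytic function divided by a monomial. So is a restricted analytic function of such terms: use (ii), after fixing the signs of the arguments plus or minus $1$. If the term is nonzero along $c$, we apply (i). If it vanishes along $c$, then it vanishes on an open set, because $u$ is generic along $c$. It therefore vanishes on the whole punctured neighbourhood.

It follows that any given definable function of $u$ can be put in this form, and that any given definable condition on $u$ that holds along $c$ can be made to hold on a punctured neighbourhood.

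Choose definable analytic generators of the ideal of $X$ on an open member of $c$ in $W\sm D$. Write them as $a(u)G(b(u),y/\delta(u))$, by Lemma \ref{lem:expand}, where the boxes $|y_j|<\delta_j(u)$ lie in that open set. Apply the preceding paragraph to $h,a,b,\delta$ and to the set where these expressions hold. Since $y$ vanishes along $c$, (ii) makes $b$ and $y/\delta$ analytic and zero at $\lim c$. Up to monomial factors, the generators are now analytic at $\lim c$. This proves $(*)$.

For each such $c$, choose a smaller closed ball in $(*)$. Every type containing $L\sm E$ specializes to one of these types $c$. By compactness, finitely many of the smaller balls cover $L\sm E$. Pass to a tower that dominates the corresponding towers. The ideals of $(*)$ pull back to a system whose domain contains $\ol{L\sm E}$. Apply Lemma \ref{lem:glue}.
\end{proof}

\section{Equivariant desingularization theorems}\label{sec:proofs}

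Let $D$ be a boundary divisor. Let $X$ be an invariant closed definable transverse submanifold of $W\sm D$, of codimension $m$.

\subsection{Desingularization along a stratum}\label{subsec:stratum}
Let $F\subset D$ be invariant, closed and definable, with regular part $S$, and let $N$ be a positive integer. Let $d$ be the distance to $F$, for a definable metric that is locally comparable to the coordinate metrics.

For a tower $W'\to W$ over $F$, let $K(W')$ be the set of points over $S$ that are limits of points of $W\sm D$ along which $d^N/x_D$ is bounded. This set is definable. It is invariant if the tower is, since analytic isomorphisms are locally bi-Lipschitz. We use the same notation for towers defined only near part of $S$, and for the families and fibres introduced below.

\begin{proposition}\label{prop:stratum}
There are an invariant tower $W'\to W$ over $F$, and an invariant dense open definable set $S'\subset S$, such that $\ol X$ is good at every point of $K(W')$ over $S'$.
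\end{proposition}

\begin{proof}
\emph{Step 1. Translates of a tower.}
Apply Lemma \ref{lem:nosym} with $L=\{d^{N+1}\le x_D\}$. We get a tower $Y=Y_\ell\to\dots\to Y_0=W$ over $F$ such that $\ol X$ is good on $K(Y)$.

Choose a dense open definable set $S_0\subset S$ with two properties. First, each component of $S_0$ has a neighbourhood with definable analytic coordinates $(s,\nu)\in S_0\times Q$, in which $S=\{\nu=0\}$. Second, all strata of the $Y_j$, and of the centres, that lie over $S_0$ are submersive over it.

Let $s\in S$. Call an analytic germ $\theta:(W,s)\to W$ \emph{admissible} if $\theta(s)\in S_0$, $\theta^*\cI_S=\cI_S$, and $\theta$ multiplies the equation of each face by a unit. We do not require $\theta$ to be an isomorphism along $S$.

The tower $Y$ pulls back to a tower $\theta^*Y$ near $s$. Indeed, in suitable coordinates on the source, $\theta(s,\nu)=(\phi(s,\nu),\nu)$. The fibre product with $Y_j$ is then the subset of $S\times Y_j$ on which the $S_0$-coordinate of $y\in Y_j$ equals $\phi(s,\nu(y))$. On the strata over $S_0$ we have $\nu=0$. So this equation is transverse to all strata of $Y_j$ and of its centre, by the choice of $S_0$.

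Put $\mu=\ell+2$. We claim that $\theta^*Y$ depends only on $\theta$ modulo $\cI_S^{\mu+1}$. Say that two mappings to $Y_j$ are \emph{$\kappa$-close} if their coordinates agree modulo $\cI_S^\kappa$, and the ratios of their boundary coordinates are $1$ modulo $\cI_S^\kappa$. Two admissible germs that agree modulo $\cI_S^{\mu+1}$ are $\mu$-close.

The ideal of each centre contains the pull-back of $\cI_S$. By Nakayama's lemma, two mappings that are $\kappa$-close, with $\kappa\ge2$, therefore pull the centre back to the same submanifold. Their lifts are $(\kappa-1)$-close, since $r$ divides $\cI_S$. The claim follows by induction.

\smallskip
\emph{Step 2. A definable family of good translates.}
Let $\cF_s$ be the set of admissible germs $\theta$ at $s$ such that $\ol X$ is good at every point of $K(\theta^*Y)$ over some neighbourhood of $s$. Give $\cF_s$ the topology induced by $\mu$-jets at $s$. If $s\in S_0$, then $\cF_s$ contains the identity. If $\gamma\in\cG$ and $\gamma(s')=s$, then $\theta\mapsto\theta\circ\gamma$ is a homeomorphism $\cF_s\to\cF_{s'}$.

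In the coordinates of Step 1, let $t_\theta(s)$ be the Taylor polynomial of order $\mu$ of $\theta(s,\cdot)$. All polynomials that arise in this way form a definable manifold $\cT$ over $S_0$. Local analytic sections of $\cT$ correspond to admissible germs modulo $\cI_S^{\mu+1}$.

Pulling back $Y$ by evaluation gives a definable tower $\bY$ on a neighbourhood of $\cT\times\{0\}$ in $\cT\times Q$. Its restriction to the section $t_\theta$ is $\theta^*Y$. We pull back $X$, $D$, $d$ and $x_D$ to $\cT\times Q$ by the projection to $S_0\times Q$.

\smallskip
\noindent\emph{Claim.} There are a dense open definable set $S_1\subset S_0$, and a finite disjoint union $T$ of definable submanifolds of $\cT$, submersive onto $S_1$, with the following properties.
\begin{enumerate}
\item[(a)] In $\bY|_T$, the set $\ol X$ is good, and submersive over $T$, at every point of $K(\bY|_T)$.
\item[(b)] For $s\in S_1$, there is a dense open set $\cF_s^\circ\subset\cF_s$ such that $t_\theta$ is a section of $T$ for every $\theta\in\cF_s^\circ$. The mapping $\theta\mapsto t_\theta(s)$ is continuous from $\cF_s^\circ$ onto $T_s$.
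\item[(c)] Let $\theta\in\cF_s^\circ$, and take local product coordinates $(s,\tau)$ on $T$ in which $t_\theta=\{\tau=0\}$. The nearby sections $\{\tau=\mathrm{const}\}$ define elements of $\cF_s^\circ$, which tend to $\theta$ as $\tau\to0$. In particular, the mapping in (b) is open.
\end{enumerate}

To prove the claim, consider the set of $t\in\cT$ such that, in the fibre $\bY_t$, the closure of the fibre of $X$ is good on $K(\bY_t)$. It is definable, by Tamm's theorem. Using Lemma \ref{lem:fibres} and descending induction on dimension, partition it into finitely many definable submanifolds $T_i$, each satisfying (a). Choose $S_1$ so that each $T_i$ is submersive over $S_1$, and work over $S_1$ from now on.

By (a), every section of some $T_i$ defines germs in $\cF$. Conversely, let $\theta\in\cF_s$. Lemma \ref{lem:fibres}, applied to $\theta^*Y$, shows that $t_\theta$ is a section of some $T_i$ near each point of a dense subset of a neighbourhood of $s$.

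Let $A$ be the set of $\mu$-jets of the germs defined by sections of the $T_i$. It is definable, and its closure $\ol A$ contains the $\mu$-jet of every element of $\cF_s$. Restricting a jet to the variables $\nu$ gives a mapping $\ev:\ol A\to\cT$, where the closure is taken among jets of admissible germs. Let $A^\circ$ be the union over $i$ of the interiors, relative to $\ol A$, of the sets $\ev^{-1}(T_i)$. Then $A\cap A^\circ$ is dense in $\ol A$. By Lemma \ref{lem:fibres}(1), we can shrink $S_1$ so that it is dense in each fibre of $\ol A$.

Let $T=\ev(A\cap A^\circ)$, and let $\cF_s^\circ$ consist of the elements of $\cF_s$ whose jet is in $A^\circ$. For such a germ $\theta$, the jets at nearby points are in $A^\circ$ and lie over the same $T_i$. So $t_\theta$ is a section of $T_i$. The nearby constant sections of $T_i$ also have their jets in $A\cap A^\circ$. Hence $T\cap T_i$ is open in $T_i$, and (a), (b), (c) follow.

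\smallskip
Put $\Omega_0=W\sm(F\sm S_1)$ and $\cG_0=\cG|\Omega_0$. Until the last paragraph of the proof, towers will be invariant only under $\cG_0$. By Lemmas \ref{lem:boundary} and \ref{lem:system}, we can begin with a tower $W'\to W$ over $F$ such that the inverse image of $F$ is a boundary divisor $E$, and $\cI_D+\cI_S^N$ is monomial over $\Omega_0$. These properties persist under further towers over $F$.

Let $\Omega_1\subset W'$ be the open set, over $\Omega_0$, where $\cI_D$ generates $\cI_D+\cI_S^N$. It is the union of $W\sm D$ and the part of $K(W')$ over $S_1$.

\smallskip
\emph{Step 3. The family defines invariant systems.}
Near the inverse image of $S_1$, the coordinates of Step 1 map $W'$ to $S_1$. Form $\cW=W'\times_{S_1}T$.

Let $w\in W'$ lie over $s\in S_1$. Call $t\in T_s$ \emph{$j$-active} at $w$ if $\cW\to T\times Q$ lifts analytically to $\bY_j$ near $(w,t)$. The $j$-active pairs form an open definable set, by Tamm's theorem. Call $\theta\in\cF_s$ \emph{$j$-active} at $w$ if $W'\to W$ lifts to $\theta^*Y_j$ near $w$. If $\theta\in\cF_s^\circ$ and $t_\theta(s)$ is $j$-active, then so is $\theta$. Suppose that
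\begin{equation}\label{eq:active}
\text{\emph{for every $w$ over $s\in S_1$, the $j$-active $t$ are dense in $T_s$.}}
\end{equation}

We define $\fJ_j$ as follows.
\begin{itemize}
\item If $j<\ell$, pull back to $\cW$ the ideal $\fa_C$ of the centre in $\bY_j$. For $w$ over $S_1$, let $\fJ_j(w)$ consist of its coefficient ideals at all $j$-active pairs $(w,t)$. Add the unit ideal at every point over $\Omega_0$.
\item If $j=\ell$ and $w\in\Omega_1$ lies over $S_1$, then each active pair $(w,t)$ maps to a point of $K(\bY|_T)$. By (a), we can pull back the ideal of $\ol X$ from $\bY|_T$. Let $\fJ_\ell(w)$ consist of its coefficient ideals at these pairs. At points of $W\sm D$, take the ideal of $X$.
\end{itemize}

Each $\fJ_j$ is a system. Indeed, by cell decomposition there are finitely many definable analytic sections of the set of active pairs, over cells of $W'$, that meet every component of every fibre. After subdivision, they extend to definable analytic sections of the active set over open sets. The coefficient ideals along these sections are tame, by \S\ref{subsec:tame}. Outside $E$, they are the unit ideal if $j<\ell$, and the ideal of $X$ if $j=\ell$.

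To prove invariance, we describe the coefficient ideals without coordinates. For $\theta$ that is $j$-active at $w$, let $\cI_\theta\subset\cO_{W',w}$ be the pull-back of the corresponding ideal on $\theta^*Y_j$. We claim that $\cJ$ is one of the coefficient ideals at $w$ if and only if the following holds:
\begin{quote}
there is a non-empty open set $O\subset\cF_s$ of $j$-active germs such that $\cJ=\sum_{\theta\in O'}\cI_\theta$ for every non-empty open set $O'\subset O$.
\end{quote}

Suppose that $\cJ$ is the coefficient ideal at $(w,t)$. Let $O\subset\cF_s^\circ$ be the inverse image, under (b), of a connected neighbourhood of $t$ consisting of active points. Every $\cI_\theta$ with $\theta\in O$ lies in $\cJ$. By (c), any $O'$ contains all constant sections near one of its elements, and their ideals generate $\cJ$.

Conversely, given $O$, we can shrink it, by (b), (c) and \eqref{eq:active}, so that it lies in $\cF_s^\circ$ and maps into one component of the active set. The same computation then identifies $\cJ$ with a coefficient ideal.

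The displayed condition is preserved by $\theta\mapsto\theta\circ\gamma$. So $\fJ_j$ is invariant under $\cG_0$.

\smallskip
\emph{Step 4. Domination of the generic translate.}
Condition \eqref{eq:active} is trivial for $j=0$. Suppose that it holds for some $j<\ell$. Apply Lemma \ref{lem:system} to $\fJ_j$, and extract $a$-th roots along the faces over $F$, where $a$ is the integer used to define $\fa_C$.

Let $w'$ be a point of the new manifold over $w$, and let $t$ be $j$-active at $w$. The coefficient ideal at $(w,t)$ pulls back to an ideal $(m^a)$ at $w'$, with $m$ a monomial. So the generators of $\fa_C$ pull back to functions $m^ah_i$, and some $h_i(w',\cdot)$ does not vanish identically near $t$. At the points $t'$ where this function is nonzero, $\fa_C$ pulls back to $(m^a)$. By \eqref{eq:lift}, these points are $(j+1)$-active at $w'$, and they accumulate at $t$.

Hence \eqref{eq:active} holds for $j+1$ on the new manifold. After $\ell$ steps, it holds for $j=\ell$.

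\smallskip
\emph{Step 5. Conclusion.}
The system $\fJ_\ell$ has domain $\Omega_1$, and outside $E$ its members are the ideal of $X$. By Lemma \ref{lem:glue}, we obtain a $\cG_0$-invariant tower over $F$ such that $\ol X$ is good at all points of $K$ over $S_1$.

By Lemma \ref{lem:generic}, there is a $\cG$-invariant tower $W'\to W$ over $F$ with the same property over a dense open definable subset of $S$. The points of $K(W')$ at which $\ol X$ is not good form an invariant definable set, whose image in $S$ is nowhere dense. Let $S'$ be the complement in $S$ of the closure of this image.
\end{proof}

\subsection{Passage to all points}\label{subsec:all}

\begin{proposition}\label{prop:core}
There is an invariant tower over $D$ after which $\ol X$ is good everywhere.
\end{proposition}

\begin{proof}
Let $B\subset D$ be the set of points where $\ol X$ is not good. We first prove the following statement, for all $(W,D,X)$, by induction on $\dim c$:

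\smallskip
\noindent\emph{If $c$ is a type containing $W\sm B$, then there is an invariant tower over $B$ after which $\ol X$ is good at $\lim c$.}
\smallskip

By Lemma \ref{lem:boundary}, we can make $B$ a boundary divisor. Rename this divisor $D$, and replace $X$ by $\ol X\sm D$.

Among the invariant closed definable sets $F\subset D$ such that $L\cap D\subset F$ for some closed member $L$ of $c$, choose one of least dimension. If $F=\emptyset$, then $\lim c\notin D$ and we are done. Otherwise, the {\L}ojasiewicz inequality gives $N$ such that $d^N/x_D$ is bounded on $L\sm D$. Take $\sigma:W'\to W$ and $S'$ from Proposition \ref{prop:stratum}.

Every closed member $L'$ of the lift of $c$ meets $\sigma^{-1}(S')$. For otherwise $\sigma(L')\cap L$ would meet $D$ only in $F\sm S'$, which is invariant, closed and of smaller dimension. So $c$ has a specialization $c'$ on $W'$ that contains $\sigma^{-1}(S')$. It also contains the closure of $L\sm D$. Hence it contains $K(W')$, and $\ol X$ is good along $c'$.

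Since $c'$ lies over $D$ and $c$ does not, we have $\dim c'<\dim c$. Apply the inductive hypothesis to $c'$. The resulting tower is an isomorphism over an open member of $c'$. So $c'$ remains a specialization of $c$, and $\lim c=\lim c'$ is a good point. This proves the statement.

For each type $c$ containing $W\sm D$, we now have an invariant tower $W_c\to W$ over $D$, and a compact definable neighbourhood of $\lim c$ inside the good locus $\Omega_c\subset W_c$. By compactness, finitely many of these neighbourhoods cover $W\sm D$. Let $W^*$ be an invariant tower over $D$ that dominates the corresponding $W_c$. The inverse images of the chosen neighbourhoods are closed and cover a dense subset of $W^*$, so they cover $W^*$.

The sets $\Omega_c$, and the ideals of $\ol X$ on them, are invariant. Their pull-backs form an invariant system with domain $W^*$. Lemma \ref{lem:glue} completes the proof.
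\end{proof}

\subsection{Proofs of the main theorems}\label{subsec:final}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:face}, we can assume that $Z$ is transverse. Repeat the proof of Lemma \ref{lem:boundary} for $F=\ol Z\sm Z$, using Proposition \ref{prop:core} in place of \eqref{eq:face} for the pieces that lie in the interior. The inverse image of $F$ becomes a boundary divisor $D$, and $Z$ is closed in the complement of $D$.

If $Z$ has positive codimension, apply Proposition \ref{prop:core}. If it has codimension zero, then $\ol Z$ is a union of components of the manifold. This completes the induction on $n$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:emb} and \ref{thm:rect}]
Let $W\subset V$ be a compact domain with analytic boundary that contains the given sets in its interior. Let $\cG$ consist of the isomorphisms between open subsets of the interior that preserve these sets.

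For Theorem \ref{thm:emb}, apply the preceding proof to $Z=U$. All centres lie over $X$, so the tower extends to $V$.

For Theorem \ref{thm:rect}, let $F_{n-1}$ be the union of the topological boundaries of the $X_i$. Define $F_{j-1}$ by removing from $F_j$ the points near which $F_j$ is a $j$-dimensional manifold and each $X_i\cap F_j$ is empty or all of $F_j$. This filtration is invariant. As in the preceding proof, we can make the inverse image of every $F_j$ a boundary divisor. Each stratum of $V'$ then maps into one component of $V\sm F_{n-1}$ or of some $F_j\sm F_{j-1}$. Each $X_i$ is a union of such components.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonemb}]
Let $X'$ be the closure of $\sigma^{-1}(U)$ in Theorem \ref{thm:emb}. It remains to lift a local isomorphism $\gamma$ of $X$.

Let $V_a$ and $V_b$ be submanifold germs of least dimension containing the germs of $X$ at $a$ and $b=\gamma(a)$. Extend $\gamma$ and $\gamma^{-1}$ to analytic mappings between $V_a$ and $V_b$. The composites are the identity on $X$, so by minimality their derivatives at $a$ and $b$ are the identity. Hence $\gamma$ extends to an isomorphism $V_a\to V_b$, and then to a germ of an isomorphism of $V$ preserving $X$.

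This germ lifts to $X'$. The lift depends only on $\gamma$, since the interior of $X'$ is dense. So the local lifts glue.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Let $G$ be the group. The isomorphism $(g,v)\mapsto(g,gv)$ of $G\times V$ preserves the product of $G$ with each successive centre, so it lifts analytically. The same argument applies to a local flow. This proves (1).

For (2), double $X'$ across each of its faces by putting $x_i=t_i^2$. Face-preserving local isomorphisms lift to the double.
\end{proof}

\end{document}
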